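# Graph diameter in critical long-range percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study graph distances in long-range percolation on $\mathbb Z^d$, $d\le5$, at the percolation threshold. Edge probabilities decay as $|x-y|^{-d-\alpha}$ and the model is sufficiently spread out. Mean-field theory breaks down when $\epsilon:=3\alpha-d$ is positive. For small $\epsilon>0$ we prove that the diameter in a box of side $L$, and the distance between connected sites at separation $L$, grow as $L^{\alpha-\frac3{16}\epsilon+o(\epsilon)}$. This confirms a field-theoretic prediction from 1999. At $\epsilon=0$ the distance between connected sites is $L^{d/3}(\log L)^{-3/16+o(1)}$. We obtain the corresponding growth rates of intrinsic balls as well.

## 1. Main result

Fix $d\ge1$, an exponent $s=d+\alpha\in(d,2d)$ and a range $R\ge1$. Join distinct sites $x,y\in\mathbb Z^d$, independently, with probability

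$$p_{xy}:=1-e^{-\beta q(x-y)},\qquad q(x):=R^{\alpha}(|x|\vee R)^{-s},$$

where $|\cdot|$ is the Euclidean norm. Let $D(x,y)$ be the graph distance and $B(x,n):=\{y:D(x,y)\le n\}$. Let $\mathbb G_L$ be the graph induced on $\Lambda_L:=[-L,L]^d\cap\mathbb Z^d$, and let $D_L$ be the largest diameter of a connected component of $\mathbb G_L$.

When all nearest-neighbor edges are added, Biskup [7] proved that $D_L=(\log L)^{\Delta+o(1)}$ with $\Delta^{-1}=\log_2(2d/s)$. We ask the same question at the threshold $\beta_c$ at which an infinite cluster appears. The answer depends on

$$\epsilon:=3\alpha-d .$$

For $\epsilon<0$ and $\alpha<2$, critical clusters behave like branching random walks, for which Euclidean scale $L$ corresponds to graph distance $L^\alpha$. For $\epsilon>0$ cycles matter on every scale, and no closed formula for the exponent has been proposed. Janssen, Oerding, van Wijland and Hilhorst [15] predicted that, to first order in $\epsilon$, it equals

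$$z:=\alpha-\tfrac{3}{16}\epsilon .$$

**Theorem 1.1.** *Let $d\le5$. There is $R_0$, and for each $\eta>0$ there is $\epsilon_\eta>0$, such that for $R\ge R_0$, $0<\epsilon\le\epsilon_\eta$ and $\beta=\beta_c$,*

$$\lim_{L\to\infty}\mathbb P\bigl(L^{z-\eta\epsilon}\le D_L\le L^{z+\eta\epsilon}\bigr)=1 .$$

The same scale governs point-to-point distances and volume growth.

**Theorem 1.2.** *Let $d\le5$. There are $R_0$ and $\epsilon_0>0$ such that, for $R\ge R_0$, $0\le\epsilon\le\epsilon_0$ and $\beta=\beta_c$, some increasing function $\ell(\cdot)$ has the following properties.*

1. *The ratio $D(0,x)/\ell(|x|)$ is tight in $(0,\infty)$:*
$$\lim_{M\to\infty}\liminf_{|x|\to\infty}\mathbb P\bigl(\ell(|x|)/M\le D(0,x)\le M\ell(|x|)\bigm| 0\leftrightarrow x\bigr)=1 .$$
2. *$\mathbb E|B(0,\ell(r))|\asymp r^\alpha$ as $r\to\infty$.*
3. *If $0<\epsilon\le\epsilon_\eta$, then $r^{z-\eta\epsilon}\le\ell(r)\le r^{z+\eta\epsilon}$ for large $r$. If $\epsilon=0$, then $\ell(r)=r^{d/3}(\log r)^{-3/16+o(1)}$.*

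Thus intrinsic balls grow superlinearly. For $\epsilon>0$, the upper and lower growth exponents of $\mathbb E|B(0,n)|$ are both $1+\frac{9}{16d}\epsilon+o(\epsilon)$. For $\epsilon=0$ we have $\mathbb E|B(0,n)|=n(\log n)^{3/16+o(1)}$.

We do not prove that $\log\ell(r)/\log r$ converges for fixed $\epsilon>0$. The theorems locate its upper and lower limits to within $o(\epsilon)$. The range $R$ must be large, but it need not grow as $\epsilon\downarrow0$.

Sect. 2 reviews earlier work. Sect. 3 introduces a flow over length scales and solves it, subject to two propositions. Sects. 4 and 5 deduce Theorems 1.2 and 1.1. The two propositions are proved in Sects. 6 and 7.

## 2. Related work

Above the threshold, the polylogarithmic law for $d<s<2d$ is due to Biskup [6, 7], with a volume bound by Trapman [19]. It was sharpened by Biskup and Lin [9] and by Biskup and Krieger [8]. For $s=2d$, Ding and Sly [12] and Bäumler [4] established a power law.

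At the threshold there is no infinite cluster when $d<s<2d$ (Berger [5]). For $\epsilon<0$ and large $R$ the triangle condition holds (Heydenreich, van der Hofstad and Sakai [13]). Kozma and Nachmias [16] showed how that condition leads to linear growth of intrinsic balls.

The closest earlier work is Hutchcroft's series [14]. Without assuming that $R$ is large, it finds the two-point function and the cluster volumes for $\epsilon=0$, and for $\epsilon>0$ when $\alpha<1$. We take several ideas from it: differentiation in a cutoff on the edge length, the covariance inequality (3.4), the vertex factor $V$, and the evaluation of second-order terms through tree diagrams. In those ranges, the two-point function and the order of $V$ obtained below are also his results. We derive what we need afresh, because our estimates must be uniform in $\epsilon$.

Those results do not determine the distance exponent, which is not expected to follow from the volume exponents. The new difficulty is monotonicity. The event that two sites are connected, but only by long paths, is neither increasing nor decreasing, and deleting one cluster can lengthen the geodesics of another. Sect. 6 deals with this.

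The prediction $z$ is equation (51) of [15]; see [17] for simulations. Rigorous $\epsilon$-expansions exist for long-range spin models (Slade [18]), and our way of locating the critical point goes back to Bleher and Sinai [10]. For planar percolation the intrinsic metric has a scaling limit [11], but its exponent has not been computed. We know of no earlier determination, even to first order, of a non-mean-field distance exponent for critical percolation on $\mathbb Z^d$.

## 3. The flow of scales

Throughout, $d\le5$ and $0\le\epsilon\le\frac1{10}$, so that $\frac13\le\alpha\le1.7$. Constants depend only on $d$ and on indices such as $n$ and $p$. In Sects. 4 and 5 they may also depend on $R$ and $\epsilon$.

### 3.1 Adding edges scale by scale

Let $\rho$ be a smooth radial probability density supported in $\{|x|\le\frac12\}$, and let $h:=\rho*\rho$. There is $b=b(s)>0$ with $\int_0^\infty r^{-s-1}h(x/r)\,dr=b|x|^{-s}$. For $t\ge0$ set

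$$r_t:=c_0Re^t,\qquad J_t(x):=\beta b^{-1}R^\alpha r_t^{-s}h(x/r_t),\qquad j_t:=\sum_xJ_t(x),\qquad m_t:=\int_t^\infty j_{t'}\,dt' .$$

For a large constant $c_0$, the kernel $\beta q-\int_0^\infty J_t\,dt$ is nonnegative and vanishes for $|x|\ge r_0$. Let $\omega_0$ be percolation with this kernel. Obtain $\omega_t$ from it by opening each edge $uv$ at rate $J_t(u-v)$. Then $\omega_t$ has no edge longer than $r_t$, and $\omega_\infty$ is our graph. Riemann sums give

$$m_t\asymp\beta e^{-\alpha t},\qquad j_t/m_t=\alpha+O(1/r_t),\qquad J_t(x)=(1+O(1/r_t))\,j_tr_t^{-d}h(x/r_t).\tag{3.1}$$

Quantities without a time index refer to $\omega_t$, and $\partial$ means $d/dt$. Let $K_x$ be the cluster of $x$. Let $N:=D+1$, which is exactly additive across an edge joining two clusters. Define

$$\chi_n:=\mathbb E|K_0|^{n-1},\qquad \chi:=\chi_2,\qquad H:=\mathbb E\sum_{x\in K_0}N(0,x),$$

$$\zeta:=\frac{\chi_3}{\chi},\qquad \ell:=\frac H\chi,\qquad V:=\frac{\zeta}{\chi^2},\qquad Z:=\frac\ell\chi,\qquad g:=\frac{\zeta^2}{\chi r^d},\qquad a:=j\chi .$$

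Informally, large clusters have volume $\zeta$ and intrinsic size $\ell$, and there are $1/g$ of them in a box of side $r$. In the branching approximation $V$ and $Z$ would be constant. We will show that $Z$ decays like $V^{3/8}$. Note that $jr^{-d}\zeta^2=ag$.

We use the Harris and BK inequalities and two facts from [3]. First, $1/\chi$ is a Lipschitz function of the kernel in the $\ell^1$ norm. Second, $\chi_n\le C_n\chi^{2n-3}$. So all moments of $|K_0|$ are locally bounded while $\chi<\infty$. This justifies the formula

$$\partial\,\mathbb Ef=\tfrac12\sum_{u,v}J(u-v)\,\mathbb E\nabla_{uv}f,\qquad \nabla_{uv}f:=f(\omega\cup\{uv\})-f(\omega),\tag{3.2}$$

for the cluster observables used below.

### 3.2 Basic inequalities

For a tuple $A$ of sites, let $1_A$ be the indicator that they all lie in one cluster, which we then call $K_A$. Put $\tau_A:=\mathbb E1_A$ and $\tau(x):=\tau_{0x}$. Juxtaposition of tuples means concatenation. We write $\mathbb E^S$ for expectation with the vertices of $S$ deleted. An *$A$-function* is an increasing function $f$ with $0\le f\le1_A$ that depends only on the graph $K_A$.

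Given one cluster, the rest of the graph is percolation with that cluster deleted. Hence, if $f\ge0$ is any function of $K_A$ that vanishes when $1_A=0$, and $f'$ is an $A'$-function, then

$$F(f,f'):=\mathbb Ef\,\mathbb Ef'-\mathbb E[ff'(1-1_{AA'})]=\mathbb E\bigl[f\,(\mathbb Ef'-\mathbb E^{K_A}f')\bigr]\ge0 .\tag{3.3}$$

If $f$ is also an $A$-function, the Harris inequality gives

$$\operatorname{Cov}(f,f')\ge0,\qquad F(f,f')+\operatorname{Cov}(f,f')=\mathbb E[ff'1_{AA'}]\le\tau_{AA'} .\tag{3.4}$$

Both statements also hold under $\mathbb E^S$.

For $\lambda\ge0$ let $\Psi_{xy}:=e^{-\lambda N(x,y)}1_{xy}$ and $G(x):=\mathbb E\Psi_{0x}$. For $\lambda=0$ we have $G=\tau$.

**Lemma 3.1.** *$\partial G\le G*J*G$.*

*Proof.* Let $E_{uv}$ be the event $N(x,u)+N(v,y)<N(x,y)$. The events $E_{uv}$ and $E_{vu}$ are disjoint, and $\nabla_{uv}\Psi_{xy}$ vanishes outside their union. On $E_{uv}$ it equals $\Psi_{xu}\Psi_{vy}-\Psi_{xy}$.

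On $E_{uv}$, every geodesic from $v$ to $y$ avoids $\mathcal B:=B(x,D(x,u))$, since otherwise $N(x,y)<N(x,u)+N(v,y)$. Condition on $\mathcal B$ and on all edges touching it. This fixes $\Psi_{xu}$ and leaves the other edges independent. So $\mathbb E[\Psi_{xu}\Psi_{vy};E_{uv}]\le\mathbb E\Psi_{xu}\,\mathbb E\Psi_{vy}$. Now use (3.2). ∎

### 3.3 Solving the flow

Let $\bar g>0$ be a small constant; the constants $c,C$ do not depend on it. Call $t$ *regular* if $|m\chi-1|\le\frac1{100}$ and $g\le\bar g$ on $[0,t]$.

Suppose $|m_0\chi-1|\le\frac1{100}$ at time $0$. Then $\beta\le C$ because $\chi\ge1$, and $\beta\ge c$ because $\chi\le2$ for small $\beta$. So at time $0$ we have $\chi_n\le C_n$ and $g\le CR^{-d}$. For large $R$, at regular times,

$$\chi\asymp e^{\alpha t},\qquad 0.3\le a\le1.75 .$$

**Proposition 3.2.** *If $\bar g$ is small and $R$ is large, then at regular times*

$$\partial\log\chi,\quad \tfrac12\,\partial\log\zeta,\quad \partial\log\ell\quad\text{all equal}\quad a(1+O(g)),\tag{3.5}$$

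*and, for all integers $n,p\ge2$,*

$$\chi_n\le C_n\zeta^{n-2}\chi,\qquad \sum_x|x|^p\tau(x)\le C_pr^p\chi,\qquad \mathbb E\sum_{x\in K_0}N(0,x)^2\le C\ell^2\chi .\tag{3.6}$$

**Proposition 3.3.** *For each $\eta>0$ there are $g_\eta>0$ and $t_\eta<\infty$ such that, if $t\ge t_\eta$ is regular and $g_t\le g_\eta$, then*

$$cg\le-\partial\log V\le Cg,\qquad \Bigl|\frac{\partial\log Z}{\partial\log V}-\frac38\Bigr|\le\eta .$$

These two propositions give the following.

**Theorem 3.4.** *If $R\ge R_0$, $\epsilon\le\epsilon_0$ and $\beta=\beta_c$, then every $t$ is regular and $m\chi\le1+C\bar g$. The function defined by $\ell(r_t):=\ell_t$ satisfies part 3 of Theorem 1.2.*

*Proof.* The values of $\beta$ for which $|m\chi-1|\le\frac1{100}$ at time $0$ form a compact interval. For such $\beta$, let $t_*$ be the first time at which $|m\chi-1|=\frac1{100}$.

*The coupling stays small.* Put $\tilde g:=V^2R^{-d}e^{\epsilon t}$. Up to time $t_*$ we have $g=V^2\chi^3r^{-d}\asymp\tilde g$. At regular times $\partial\log\tilde g=\epsilon+2\,\partial\log V$ is bounded. Take $t_1,g_1$ from Proposition 3.3 with $\eta=1$. For large $R$, $\tilde g$ is as small as we please up to time $t_1$. After that, as long as $g\le g_1\wedge\bar g$,

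$$\epsilon-C\tilde g\le\partial\log\tilde g\le\epsilon-c\tilde g .\tag{3.7}$$

For small $\epsilon_0$ the upper bound keeps $g$ below $\frac12(g_1\wedge\bar g)$. So every $t\le t_*$ is regular.

*Choice of $\beta$.* By (3.5),

$$\partial\log(m\chi)=\frac jm\bigl(m\chi(1+O(g))-1\bigr).\tag{3.8}$$

Hence $m\chi$ leaves $[0.99,1.01]$ transversally if $t_*<\infty$. Since $1/\chi$ is continuous in $(t,\beta)$, the sets of $\beta$ that exit upward and downward are relatively open. They are disjoint, and each contains an endpoint of our interval. So $t_*=\infty$ for some $\beta$. For this $\beta$, (3.8) also forces $m\chi\le1+C\bar g$ at all times.

*This $\beta$ is critical.* The expected cluster size is finite below $\beta_c$ [1]. Since $\chi_t\to\infty$, we get $\beta\ge\beta_c$. Lemma 3.1 gives

$$\tau_\infty(x)-\tau_t(x)\le\int_t^\infty\|J\|_\infty\chi^2\le C\chi_tr_t^{-d}.\tag{3.9}$$

The right side tends to zero, so $\tau_\infty(x)\to0$ as $|x|\to\infty$. An infinite cluster is unique if it exists [2], and by the Harris inequality it would keep $\tau_\infty$ bounded below. Hence $\beta\le\beta_c$.

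*Asymptotics.* By (3.7), for large $t$ we have $\tilde g\asymp\epsilon$ if $\epsilon>0$ and $\tilde g\asymp1/t$ if $\epsilon=0$. Thus $\log V$ equals $-\epsilon t/2$ in the first case and $-\frac12\log t$ in the second, up to terms bounded in $t$. Also $g\le g_\eta$ eventually, provided $\epsilon$ is small in terms of $\eta$. Proposition 3.3 then shows that the limit points of $\log Z/\log V$ lie within $\eta$ of $\frac38$. Finally, $\ell=Z\chi$. ∎

## 4. Volume growth

In this section and the next, $\beta=\beta_c$. Thus $\chi_t\asymp r_t^\alpha$ and $c\le\partial\log\ell\le2$.

*Proof of Theorem 1.2, part 2.* Markov's inequality in $\omega_t$ gives $\mathbb E|B(0,2\ell_t)|\ge\chi_t/2$. This yields the lower bound.

For the upper bound, (3.6) gives constants $c_1,c_2>0$, depending only on $d$, such that $\sum_xG_t(x)\le(1-c_2)\chi_t$ when $\lambda=c_1/\ell_t$. By Lemma 3.1, $\partial(1/\sum_xG)\ge-j$. Integrating from $t$ to $\infty$, and taking $\bar g$ small,

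$$\Bigl(\sum_xG_\infty(x)\Bigr)^{-1}\ge\frac{1+c_2}{\chi_t}-m_t\ge\frac{c_2}{2\chi_t},\qquad \lambda=c_1/\ell_t .\tag{4.1}$$

Since $\mathbb P(D(0,x)\le\ell_t)\le CG_\infty(x)$, the upper bound follows. ∎

**Lemma 4.1.** *For $x\ne0$ we have $\tau_t(x)\le Cr_t^{\alpha-d}(r_t/|x|)^6$ and $\tau_\infty(x)\asymp|x|^{\alpha-d}$.*

*Proof.* If $|x|\ge3r$, one of the two $\tau$-steps in $\tau*J*\tau(x)$ has length at least $|x|/3$. Bound $J$ by its supremum and use (3.6) with $p=6$. This gives $\partial\tau(x)\le Cr^{\alpha-d}(r/|x|)^6$, which also holds for $|x|<3r$ by the supremum bound alone. Integrating, and using (3.6) at time $0$, we get the first claim. With (3.9) it gives the upper bound on $\tau_\infty$.

For the lower bound take $r_t=|x|/M$, with $M$ a large constant. For $y\in\{0,x\}$ let $Y_y$ be the minimum of $4\zeta$ and the number of sites of $K_y$ within Euclidean distance $|x|/4$ of $y$. By (3.6), $\mathbb EY_y\ge\chi/2$.

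Given $\omega_t$, a later edge joins these two sets of sites with probability at least $1-\exp(-c|x|^{-s}Y_0Y_x)$. The exponent is bounded, since $|x|^{-s}\zeta^2\le Cg$. The Harris inequality now gives $\tau_\infty(x)\ge c|x|^{-s}\chi^2\ge c|x|^{\alpha-d}$. ∎

*Proof of Theorem 1.2, part 1.* Fix a large $M$ and let $r_t=|x|/M$. Then $\tau_t(x)\le CM^{-1}|x|^{\alpha-d}$.

For the lower tail, let $r_{t'}=|x|/M'$ with $M':=M^{(s+1)/(2\alpha)}$, and let $\lambda=c_1/\ell_{t'}$. Lemma 3.1 and (4.1) give

$$\mathbb P(D(0,x)\le\ell_{t'})\le CG_\infty(x)\le C\tau_t(x)+Cr_t^{-s}\chi_{t'}^2\le CM^{-1}|x|^{\alpha-d}.$$

Here $\ell_{t'}\ge\ell(|x|)/M'^2$.

For the upper tail, let $r_{t''}=M|x|$. The probability that $0$ and $x$ become connected outside the time interval $(t,t'']$ is at most $C(M^{-1}+M^{\alpha-d})|x|^{\alpha-d}$, by (3.9).

Suppose they become connected within this interval, through an edge $uv$, and that $N(0,x)>n$ in the end. Then $N(0,u)$ or $N(v,x)$ exceeds $n/2$ at that moment. By (3.3) and Markov's inequality, this has probability at most

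$$\int_t^{t''}\frac{4\|J\|_\infty\chi H}{n}\le Cr_t^{\alpha-d}\,\frac{\ell_{t''}}n\le CM^{d+2}\,\frac{\ell(|x|)}{n}\,|x|^{\alpha-d}.$$

Take $n=M^{d+3}\ell(|x|)$, divide by $\tau_\infty(x)$, and let $M\to\infty$. ∎

## 5. Diameter control

We use one consequence of (3.6) repeatedly. If $w/r_t$ is a positive power of $L$ and $r_t\le L$, then the probability that $K_0$ has Euclidean diameter above $w$ decays faster than any power of $L$.

*Proof of Theorem 1.1, lower bound.* Fix a small $\vartheta>0$, and let $r_t=L^{1-\vartheta}$ and $r_{t'}=L^{1-2\vartheta}$. With probability tending to one, every cluster of $\omega_t$ that meets $\Lambda_{L/2}$ lies in $\Lambda_L$.

The sum $\sum_{x\in\Lambda_{L/2}}|K_x|$ has mean $|\Lambda_{L/2}|\chi_t$. By (3.4) its variance is at most $|\Lambda_{L/2}|\chi_4$, which is negligible compared with the squared mean. So $\mathbb G_L$ has at least $cL^d\chi_t$ connected pairs, with probability tending to one.

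By part 2 of Theorem 1.2, the expected number of pairs in $\Lambda_L$ at graph distance at most $\ell_{t'}$ is $O(L^d\chi_{t'})=o(L^d\chi_t)$. Hence $D_L>\ell(L^{1-2\vartheta})$ with probability tending to one. Apply part 3 with $\eta/2$, and take $\vartheta$ small. ∎

The upper bound is harder. It concerns all pairs at once, and restricting to $\Lambda_L$ can lengthen geodesics. We stop the flow slightly below scale $L$ and use that the clusters present at that time are nearly independent.

*Proof of Theorem 1.1, upper bound.* We may assume $\eta<\frac14$. Set

$$r_t=L^{1-4\epsilon},\qquad w:=L^{1-2\epsilon},\qquad n:=L^{z+\eta\epsilon}.$$

Call the clusters of $\omega_t$ restricted to $\Lambda_L$ *pieces*. Call the edges opened after time $t$ *late*. They form an independent percolation with kernel $\mathcal J:=\int_t^\infty J$, whose total mass is $m_t\le2/\chi$.

*A crude bound.* A self-avoiding path with $N$ vertices has at least $N^k/k!$ weakly ordered $k$-tuples of vertices. Each tuple cuts it into $k+1$ edge-disjoint paths. So BK gives, for every $S$,

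$$\mathbb E^S\sum_{y\in K_x}N(x,y)^k\le k!\,\chi^{k+1}.\tag{5.1}$$

Since $\chi\le CL^{\alpha-4\epsilon/3}$, with probability tending to one every piece has $N\le L^{\alpha-\epsilon}$ throughout and Euclidean diameter at most $w$. Call this event $\mathcal G$.

*Chains of pieces.* Fix a large integer $p$. Let $\mathcal X$ be the sum of $\prod_{i=1}^pN(v_i,y_i)$ over all $v_1,y_1,\dots,v_p,y_p$ with these properties:

- The sites $v_i$ lie in distinct pieces of Euclidean diameter at most $w$. The site $y_i$ lies in the piece of $v_i$, and $N$ is measured in that piece.
- There are edge-disjoint paths in $\mathbb G_L$ from $y_i$ to $v_{i+1}$, $i<p$. Each begins and ends with a late edge, and its interior avoids these $p$ pieces.

Suppose $\mathcal G$ occurs and $D_L\ge n$. Connect a pair at distance $D_L$ by a path that visits each piece at most once and follows a geodesic inside it. Its segments have total $N$-length at least $n$. For large $L$ each has $N$-length at most $n/(2p)$. Choosing $p$ of the segments in all possible ways gives $\mathcal X\ge(n/2)^p/p!$.

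*The expectation of $\mathcal X$.* Given the $p$ pieces, BK bounds the probability of the connecting paths by $\prod_{i<p}Q(y_i,v_{i+1})$, where

$$Q(y,v):=\mathcal J(y-v)+\sum_{u,u'\in\Lambda_L}\mathcal J(y-u)\,\tau_\infty(u-u')\,\mathcal J(u'-v).$$

By Lemma 4.1, $\sum_vQ(y,v)\le CL^\alpha\chi^{-2}$.

If $v$ is restricted to a coordinate slab of width $4w$, this bound gains a factor $(w/L)^{1/6}=L^{-\epsilon/3}$. To see this, fix $u$ and $u'-v$, so that $u'$ ranges over a slab. Split the sum at $|u-u'|=\sqrt{wL}$. The inner part is $O((wL)^{\alpha/2})$. In the outer part the slab occupies a fraction $O(\sqrt{w/L})$ of each dyadic shell. Now recall $\alpha\ge\frac13$. The term $\mathcal J(y-v)$ is smaller still.

Reveal the $p$ pieces in order. The next piece has the law of a cluster under $\mathbb E^S$, where $S$ consists of $\Lambda_L^c$ and the earlier pieces.

If $v$ is farther than $w$ from $S$, its piece equals its cluster in $\omega_t$, outside an event of superpolynomially small probability. Cauchy–Schwarz and (5.1) then give $\mathbb E^S\sum_yN(v,y)\le2H$. The other sites $v$ are covered by $2d+p$ slabs, and for them (5.1) gives the bound $\chi^2$. Therefore

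$$\mathbb E\mathcal X\le|\Lambda_L|\,\chi^2\bigl[C_pL^\alpha(Z_t+L^{-\epsilon/3})\bigr]^{p-1}.$$

Apply part 3 of Theorem 1.2 with $\eta/4$. For $\epsilon\le\eta/3$ the bracket is then at most $C_pL^{z+\eta\epsilon/2}$. Markov's inequality gives

$$\mathbb P(\mathcal G,\ D_L\ge n)\le C_pL^{d+2\alpha-(p-1)\eta\epsilon/2}.$$

This tends to zero when $p$ is large. ∎

## 6. Taming the depleted graph

We now prove Proposition 3.2. The main task is the second moment of $N$. When two clusters merge, we must show that their geodesics are unlikely both to be long. Conditioning on one cluster depletes the graph available to the other. We measure the damage done by a finite set $S$ by

$$\delta^\lambda(S):=\sum_{x,y}\bigl(\mathbb E\Psi_{xy}-\mathbb E^S\Psi_{xy}\bigr).$$

This is increasing in $S$, invariant under translations, and at most $|S|\chi_3$.

**Lemma 6.1.** *For every $\lambda\ge0$, every finite $S$ and every tuple $A$,*

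$$\partial\delta^\lambda(S)\le2a\,\delta^\lambda(S),\tag{6.1}$$

$$\mathbb E^S\bigl[1_A\bigl(\delta^\lambda(S\cup K_A)-\delta^\lambda(S)\bigr)\bigr]\le\sum_{x,y}\tau_{Axy}.\tag{6.2}$$

*Proof.* The left side of (6.2) is $\sum_{x,y}F(1_A,\Psi_{xy})$, computed with $S$ deleted. So (6.2) follows from (3.4).

For (6.1), let $\Psi'\le\Psi$ be the value of $\Psi$ after deleting $S$. Use the events $E_{uv}$ and the ball $\mathcal B$ from the proof of Lemma 3.1. Outside $E_{uv}\cup E_{vu}$ we have $\nabla_{uv}(\Psi-\Psi')_{xy}\le0$. Always $\nabla_{uv}\Psi'_{xy}\ge\Psi'_{xu}\Psi'_{vy}-\Psi'_{xy}$. So on $E_{uv}$,

$$\nabla_{uv}(\Psi-\Psi')_{xy}\le\Psi_{xu}\Psi_{vy}-\Psi'_{xu}\Psi'_{vy}\le(\Psi-\Psi')_{xu}+(\Psi-\Psi')_{vy}.$$

Condition on $\mathcal B$ and the edges touching it. Then $\Psi_{xu}$ is fixed, so $(\Psi-\Psi')_{xu}$ is a *decreasing* function of the remaining edges. The event $E_{uv}$ implies the *increasing* event that $v\leftrightarrow y$ outside $\mathcal B$. The Harris inequality gives

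$$\mathbb E[(\Psi-\Psi')_{xu};E_{uv}]\le\mathbb E(\Psi-\Psi')_{xu}\;\tau_{vy}.$$

The other term is symmetric. Insert both bounds in (3.2) and sum over $x,y$. ∎

*Proof of Proposition 3.2.* Let $t$ be regular, and suppose that the three derivatives in (3.5) are at least $0.99a$ on $[0,t]$. We will deduce (3.6), and then (3.5), on $[0,t]$. For small $\bar g$, (3.5) strictly improves the supposition. At time $0$ all the moment bounds below hold without it, because $N(0,x)\le|K_0|$ and $|x|\le r_0|K_0|$ for $x\in K_0$. So the proposition follows by continuity.

We repeatedly use the following comparison. If $\partial X\le a(\kappa X+CY)$, $\partial Y\ge a(\kappa+c)Y$ and $X\le CY$ at time $0$, then $X\le C'Y$.

*Step 1: volume and displacement.* By (3.2) and (3.3),

$$\partial\chi_n\le\tfrac12\sum_{k=1}^{n-1}\binom nk\,j\,\chi_{k+1}\chi_{n-k+1}.$$

For $n\ge4$, induction bounds this by $na\chi_n+C_na\zeta^{n-2}\chi$. The quantity $\zeta^{n-2}\chi$ grows at rate at least $0.99(2n-3)a$, which exceeds $(n+\frac12)a$. This proves the first bound in (3.6).

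Let $X_p:=\sum_x|x|^p\tau(x)$. Lemma 3.1 gives $\partial X_p\le2aX_p+C_par^p\chi$. For $p=2$ this holds because the cross terms vanish by symmetry. For $p\ge3$ it follows by induction. Since $r^p\chi$ grows at rate at least $0.99a+2\ge2.1a$, the second bound follows.

*Step 2: lengths.* Define

$$H_2:=\mathbb E\sum_{x\in K_0}N(0,x)^2,\quad U:=\mathbb E\,|K_0|\sum_{x\in K_0}N(0,x)^2,\quad W^\lambda:=\mathbb E\,\delta^\lambda(K_0)\sum_{x\in K_0}N(0,x)^2 .$$

Let $\Theta\in[1,\infty)$ be the supremum of $H_2/(\ell^2\chi)$ over $[0,t]$.

An edge added inside $K_0$ cannot increase any of these quantities. So consider an edge from $u\in K_0$ to $v\notin K_0$. A new site $x\in K_v$ has $N(0,x)=N_1+N_2$, where $N_1:=N(0,u)$ and $N_2:=N(v,x)$. After summation the pairs $(0,u)$ and $(x,v)$ play symmetric roles. In each term below we condition on the cluster that carries the factor $N_i^2$.

For $U$, the old sites $x\in K_0$ contribute at most $aU$. The new sites contribute $(N_1+N_2)^2(|K_0|+|K_v|)$. By symmetry we may replace this by $2(N_1+N_2)^2|K_0|\le(3N_1^2+6N_2^2)|K_0|$. Hence

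$$\partial U\le4aU+6a\zeta H_2 .$$

Since $\zeta\ell^2\chi$ grows at rate at least $4.95a$, we get $U\le C\Theta\,\zeta\ell^2\chi$.

For $W^\lambda$ there are three contributions:

- The time dependence of $\delta^\lambda$ contributes at most $2aW^\lambda$, by (6.1).
- The old sites contribute at most $j\chi_3U$, by (6.2) with $S=K_0$ and $A=(v)$.
- For the new sites use $(N_1+N_2)^2\le2N_1^2+2N_2^2$, symmetry, and (6.2) with $A=(v,x)$. They contribute at most $4j(\chi W^\lambda+\chi_4H_2)$.

Thus $\partial W^\lambda\le6aW^\lambda+Ca\Theta\,\zeta^2\ell^2\chi$. Since $\zeta^2\ell^2\chi$ grows at rate at least $6.93a$,

$$W^\lambda\le C\Theta\,\zeta^2\ell^2\chi\qquad\text{uniformly in }\lambda\ge0 .\tag{6.3}$$

For $H_2$, the terms $N_1^2+N_2^2$ contribute at most $2aH_2$. To bound the cross term, take $\lambda=1/(16\ell)$ and use

$$N_1N_2\le16\ell(N_1+N_2)+2N_1^2(1-e^{-\lambda N_2})+2N_2^2(1-e^{-\lambda N_1}).$$

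Given $K_0=S$, we have

$$\sum_{v,x}J(u-v)\,\mathbb E^S(1_{vx}-\Psi_{vx})\le j\lambda H+\|J\|_\infty\delta^\lambda(S)\le\frac a{16}+Cjr^{-d}\delta^\lambda(S).$$

Combining these bounds with (6.3),

$$\partial H_2\le\tfrac52aH_2+64a\ell^2\chi+Cjr^{-d}W^\lambda\le\tfrac52aH_2+Ca(1+\bar g\Theta)\,\ell^2\chi .$$

Since $\ell^2\chi$ grows at rate at least $2.97a$, we obtain $\Theta\le C+C\bar g\Theta$. For small $\bar g$ this gives $\Theta\le C$, which completes (3.6).

*Step 3: growth rates.* Formula (3.2) gives the identities

$$\partial\chi=a\chi-\mathcal R_1,\qquad \partial\chi_3=3a\chi_3-3\mathcal R_2,\qquad \partial H=2aH-2\mathcal R_3-\mathcal R_4,\tag{6.4}$$

where, with sums over all sites other than $0$,

$$\mathcal R_1:=\sum J(u-v)F(1_{0u},1_{vx}),\qquad \mathcal R_2:=\sum J(u-v)F(1_{0u},1_{vxy}),$$

$$\mathcal R_3:=\sum J(u-v)F\bigl(N(0,u)1_{0u},1_{vx}\bigr),$$

$$\mathcal R_4:=\sum J(u-v)\,\mathbb E\bigl[1_{0uvx}\bigl(N(0,x)-N(0,u)-N(v,x)\bigr)_+\bigr].$$

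The term $\mathcal R_4$ records the shortcuts created inside a cluster.

By (3.4), $\mathcal R_1\le Cjr^{-d}\chi_4$ and $\mathcal R_2\le Cjr^{-d}\chi_5$. By (6.2), $\mathbb E[|K_0|\delta^0(K_0)]\le\chi_4$. So Cauchy–Schwarz gives

$$\mathcal R_3\le Cjr^{-d}(W^0\chi_4)^{1/2},\qquad \mathcal R_4\le Cjr^{-d}(H_2\chi_6)^{1/2}.$$

Hence $\mathcal R_1/\chi$, $\mathcal R_2/\chi_3$, $\mathcal R_3/H$ and $\mathcal R_4/H$ are all $O(ag)$. This proves (3.5). ∎

## 7. The effect of one cycle

It remains to prove Proposition 3.3, by computing $\mathcal R_1,\dots,\mathcal R_4$ to leading order.

Call a sequence of parameters $(\epsilon,R,\beta)$ and regular times $t$ *admissible* if $t\to\infty$ and $g_t\to0$. All $o(\cdot)$ terms refer to such a sequence. Since $\partial\log g$ is bounded, moving the times back by bounded amounts preserves admissibility. So an $o(\cdot)$ estimate proved for all admissible sequences holds uniformly on $[t-T,t]$ for each fixed $T$. Put $\nu_n:=\zeta^{n-2}\chi$.

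### 7.1 Reduction to trees

A *label* on $A=(x_1,\dots,x_n)$ consists of vectors $k_i\in\mathbb R^d$ with sum zero and numbers $\lambda_{ij}=\lambda_{ji}\ge0$. Its *size* is $r\sum_i|k_i|+\ell\sum_{i<j}\lambda_{ij}$. Define

$$\Phi_A:=1_A\exp\Bigl\{-\sum_{i<j}\lambda_{ij}N(x_i,x_j)\Bigr\},\qquad \hat\tau_A:={\sum}'e^{\mathrm i\sum_i k_i\cdot x_i}\,\mathbb E\Phi_A .$$

Here $\sum'$ runs over all positions with one of them held fixed. We define $\hat F_{A,A'}$ and $\hat C_{A,A'}$ in the same way from $F(\Phi_A,\Phi_{A'})$ and $\operatorname{Cov}(\Phi_A,\Phi_{A'})$. For these we use labels on $AA'$ with $\lambda_{ij}=0$ between $A$ and $A'$. For $n=2$ we write $\hat\tau_A=\hat G(k,\lambda)$. Let $\hat J$ be the Fourier transform of $J$.

For a nonempty proper subset $I$ of $A$, put $k_I:=\sum_{i\in I}k_i$ and $\lambda_I:=\sum_{i\in I,\,j\notin I}\lambda_{ij}$. Let $I*$ be $I$ with one extra site, labeled by $k_*:=-k_I$ and $\lambda_{i*}:=\sum_{j\notin I}\lambda_{ij}$. This does not increase the size of the label. We write $Iu$ when the extra site is $u$.

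Let $\mathsf T$ range over trees with leaves $A$ and internal vertices of degree three. Each edge $e$ splits $A$ into some $I$ and $I^c$. Put $k_e:=k_I$, $\lambda_e:=\lambda_I$ and

$$\Pi_{\mathsf T}:=V^{n-2}\prod_{e}\hat G(k_e,\lambda_e),\qquad\text{so that}\quad|\Pi_{\mathsf T}|\le\nu_n .$$

**Lemma 7.1.** *The following hold uniformly over labels of bounded size.*

1. *For $|A|=n$, $\ \hat\tau_A=\sum_{\mathsf T}\Pi_{\mathsf T}+o(\nu_n)$.*
2. *For $|A|,|A'|\ge2$ and $|A|+|A'|=n$, $\ \hat F_{A,A'}=\sum_{\mathsf T}\Pi_{\mathsf T}+o(\nu_n)$, where the sum is now over trees with an edge separating $A$ from $A'$.*

Part 2 needs a bound on third joint cumulants, which we denote by $\kappa_3$.

**Lemma 7.2.** *In the setting of part 2, for each nonempty proper $I\subset A$,*

$${\sum}'e^{\mathrm i\sum_i k_i\cdot x_i}J(u-v)\,\kappa_3\bigl(\Phi_{Iu},\Phi_{(A\setminus I)v},\Phi_{A'}\bigr)=o(\nu_n),$$

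*where the sum includes $u$ and $v$.*

*Proof.* Call the three tuples $A_1,A_2,A_3$, their sizes $n_1,n_2,n_3$, and the three functions $f_1,f_2,f_3$. Then $n_1+n_2+n_3=n+2$. Since $h=\rho*\rho$,

$$J(u-v)=O(jr^{-2d})\int\rho\Bigl(\frac{u-y}r\Bigr)\rho\Bigl(\frac{v-y}r\Bigr)dy,$$

with a prefactor independent of $u,v$. By translation invariance we may restrict $y$ to the unit cube and sum over all positions. Split the sum according to whether the first site of $A_3$ lies within distance $Mr$ of $y$.

*The far part.* We have

$$\kappa_3=\operatorname{Cov}(f_1f_2,f_3)-\mathbb Ef_1\operatorname{Cov}(f_2,f_3)-\mathbb Ef_2\operatorname{Cov}(f_1,f_3).$$

Conditioning on $K_{A_3}$, as in (3.3) and (3.4), gives

$$|\kappa_3|\le2\tau_{A_1A_3}\tau_{A_2}+2\tau_{A_2A_3}\tau_{A_1}+\tau_{A_1A_2A_3}.$$

By (3.6) and Cauchy–Schwarz, ${\sum}'|x_1-x_2|\tau_{A''}\le Cr\nu_{n''}$ for any tuple $A''$ of size $n''$. So Markov's inequality bounds the far part by $C\nu_n(M^{-1}+g)$.

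*The near part.* This is at most $Cjr^{-2d}\sup_y|\kappa_3(X_1,X_2,X_3)|$. Here $X_i$ is a sum of the functions $\Phi_{A_i}$ with bounded complex weights. One site of $A_i$ is confined to a ball, of radius $r$ for $i=1,2$ and radius $Mr$ for $i=3$. By multilinearity we may take the weights nonnegative.

Each $X=X_i$ is then increasing and has the form $\sum_Kf(K)$, a sum over clusters. Put $\mu_k:=\mathbb E\sum_Kf(K)^k$ and $\bar X:=X-\mathbb EX$. Given one cluster, the sum over the others is stochastically dominated by an independent copy $X'$ of $X$. So for increasing $\varphi$,

$$\mathbb E[X\varphi(X)]\le\mathbb E\sum_Kf(K)\,\varphi\bigl(f(K)+X'\bigr).$$

Taking $\varphi(x)=x$ and then $\varphi(x)=(x-\mathbb EX)^3$ yields

$$\mathbb E\bar X^2\le\mu_2,\qquad \mathbb E\bar X^4\le3\mu_2^2+\mu_4 .$$

Also, $\mu_k$ is at most $C\chi_{kn_i}$ times the volume of the ball. Hence $\|\bar X_i\|_4\le C(r^d\chi)^{1/2}\zeta^{n_i-1}$ for $i=1,2$. The same bound holds for $\|\bar X_3\|_2$ with an extra factor $M^{d/2}$. By Hölder's inequality the near part is at most $C\nu_ng^{1/2}M^{d/2}$.

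Let $g\to0$ and then $M\to\infty$. ∎

*Proof of Lemma 7.1.* Additivity of $N$ across an edge joining two clusters gives

$$\nabla_{uv}\Phi_A=\sum_I\Phi_{Iu}\Phi_{I^cv}+1_{Auv}\Bigl(\Phi_A(\omega\cup\{uv\})-\Phi_A-\sum_I\Phi_{Iu}\Phi_{I^cv}\Bigr).\tag{7.1}$$

The last term is a signed sum of boundedly many $Auv$-functions. Since $jr^{-d}\chi_{n+2}=O(g\nu_n)$, (3.2) and (3.4) give

$$\partial\hat\tau_A=\sum_{\{I,I^c\}}\hat J(k_I)\,\hat\tau_{I*}\,\hat\tau_{I^c*}+O(g\nu_n).\tag{7.2}$$

In particular $\partial\hat G=\hat J\hat G^2+O(g\chi)$. Also $\partial\log V=O(g)$. Therefore

$$\partial\Pi_{\mathsf T}=\sum_e\hat J(k_e)\,\Pi_{\mathsf T'}\Pi_{\mathsf T''}+O(g\nu_n),\tag{7.3}$$

where $\mathsf T'$ and $\mathsf T''$ are the trees on $I*$ and $I^c*$ obtained by cutting $e$. So the tree sums also satisfy (7.2).

*Part 1.* The case $n=2$ is trivial. For $n\ge3$, let $\mathcal E$ be the difference between $\hat\tau_A$ and the tree sum. The $n$ splits that cut off a single site are linear in $\mathcal E$, with coefficients of modulus at most $a$. The other splits involve smaller tuples. So, by induction,

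$$|\partial\mathcal E|\le na|\mathcal E|+o(\nu_n)\qquad\text{on }[t-T,t].\tag{7.4}$$

On this interval $\nu_n$ grows at rate $(2n-3)a+o(1)$.

If $n\ge4$, then $2n-3>n$ and $\mathcal E=O(\nu_n)$ at time $t-T$. Gronwall's inequality gives $|\mathcal E_t|\le(Ce^{-cT}+o(1))\nu_n$.

If $n=3$, the two rates agree, but $\mathcal E$ vanishes at the zero label by the definition of $V$. By (3.6) and Cauchy–Schwarz, $|\mathcal E|$ is at most $C\nu_3$ times the size of the label. At time $t-T$ that size is $O(e^{-cT})$, so we reach the same conclusion. Now let $T\to\infty$.

*Part 2.* By (3.4) and part 1, it suffices to show that $\hat C_{A,A'}$ is approximated by the sum over trees with *no* edge separating $A$ from $A'$. By (3.2), the derivative of $\operatorname{Cov}(\Phi_A,\Phi_{A'})$ is

$$\tfrac12\sum_{u,v}J(u-v)\Bigl\{\operatorname{Cov}(\nabla_{uv}\Phi_A,\Phi_{A'})+\operatorname{Cov}(\Phi_A,\nabla_{uv}\Phi_{A'})+\mathbb E[\nabla_{uv}\Phi_A\nabla_{uv}\Phi_{A'}]\Bigr\}.$$

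Insert (7.1). By (3.4), the terms containing $1_{Auv}$ or $1_{A'uv}$ contribute $O(g\nu_n)$. In the two covariances, expand $\operatorname{Cov}(f_1f_2,f_3)$ as in the proof of Lemma 7.2, and use that lemma to discard $\kappa_3$. In the last term, factor the expectation into its $u$-part and $v$-part by (3.4). The result is

$$\begin{aligned}\partial\hat C_{A,A'}={}&\sum_{\emptyset\ne I\subsetneq A}\hat J(k_I)\,\hat\tau_{I*}\,\hat C_{(A\setminus I)*,A'}+\sum_{\emptyset\ne I\subsetneq A'}\hat J(k_I)\,\hat\tau_{I*}\,\hat C_{A,(A'\setminus I)*}\\&+\sum_{\{I,I^c\}\text{ splitting both }A\text{ and }A'}\hat J(k_I)\,\hat\tau_{I*}\,\hat\tau_{I^c*}+o(\nu_n).\end{aligned}$$

By (7.3), the proposed tree sum satisfies the same equation. Indeed, each edge of a non-separating tree splits only $A$, only $A'$, or both. In the first two cases, the tree is non-separating exactly when the part containing the unsplit tuple is. In the third case it is non-separating whatever the two parts are.

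There are again $n$ linear terms, so induction gives (7.4) for the difference. Since $n\ge4$, we conclude as in part 1. ∎

### 7.2 The limit of a single tree edge

Pass to a subsequence along which $\alpha$ and $a_t$ converge, to $\alpha_*$ and $a_*$. Let $Y$ be the symmetric Lévy process with characteristic exponent

$$\psi(k):=a_*\int_0^\infty e^{\alpha_*y}\bigl(1-\hat h(e^{-y}k)\bigr)\,dy\le C|k|^2 .$$

**Lemma 7.3.** *$\chi^{-1}\hat G(k/r,\lambda/\ell)\to(1+\psi(k)+\lambda)^{-1}$. The limit is the Fourier–Laplace transform of $(Y_\sigma,\sigma)$, where $\sigma$ is an independent exponential variable of mean one.*

*Proof.* Fix a large $T$, let $t'=t-T$, and evaluate $\hat G$ at the fixed argument $(k/r_t,\lambda/\ell_t)$. Taylor's formula and (3.6) give

$$\frac{\chi_t}{\hat G_{t'}}-\frac{\chi_t}{\chi_{t'}}=\lambda\frac{Z_{t'}}{Z_t}+O\Bigl(\frac{\chi_t}{\chi_{t'}}\Bigl[e^{-2T}+\frac{\ell_{t'}^2}{\ell_t^2}\Bigr]\Bigr)=\lambda+o(1)+O(e^{-cT}).$$

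Here we used (3.5) and $0.3\le a\le1.75$.

By (7.2), $\partial(1/\hat G)=-\hat J+o(1/\chi)$ as long as $\hat G$ is of order $\chi$. This equation itself keeps $\hat G$ of order $\chi$ on $[t',t]$. Subtract the same equation at the zero label and integrate. We get

$$\frac{\chi_t}{\hat G_t}-1=\lambda+\chi_t\int_{t'}^t\bigl(j-\hat J(k/r_t)\bigr)+o(1)+O(e^{-cT}).$$

By (3.1), the integral term converges to the integral defining $\psi(k)$, truncated at $y=T$. Let $T\to\infty$. ∎

### 7.3 Proof of Proposition 3.3

Rescale positions by $r$, lengths by $\ell$, and total masses by $\nu_n$. The four-point law of positions and lengths is a positive measure. By (3.3), so are the measures defined by $F(\,\cdot\,,1_{A'})$.

Lemmas 7.1 and 7.3 and the continuity theorem show that these measures converge weakly to sums over trees. In each tree, the edges carry independent copies of $(Y_\sigma,\sigma)$, and displacements and lengths add along paths.

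The lengths in $\mathcal R_3$ and $\mathcal R_4$ are uniformly integrable. For $\mathcal R_3$ this follows from (6.3) with $\lambda=0$. For $\mathcal R_4$ it follows from

$$\mathbb E\sum_{x\in K_0}N(0,x)^{3/2}|K_0|^2\le H_2^{3/4}\chi_{10}^{1/4}\le C\ell^{3/2}\nu_4 .$$

By (3.1), we may therefore compute each $\mathcal R_i$ by integrating $h(u-v)$, times the relevant length, against the limit measure.

Let $\sigma_1,\sigma_2,\dots$ be independent exponential variables of mean one, independent of $Y$. Put $\Sigma_k:=\sigma_1+\dots+\sigma_k$ and $\mathcal I_k:=\mathbb Eh(Y_{\Sigma_k})$. A tree in which $u$ and $v$ are $k$ edges apart contributes $\mathcal I_k$. Size-biasing gives

$$\mathbb E[\Sigma_3h(Y_{\Sigma_3})]=3\mathcal I_4 .$$

Moreover, $\mathcal I_4=(2\pi)^{-d}\int\hat\rho^{\,2}(1+\psi)^{-4}$ lies in $[c,C]$.

- **$\mathcal R_1$.** One tree separates $\{0,u\}$ from $\{v,x\}$. In it, $u$ and $v$ are three edges apart. So $\mathcal R_1/(ag\chi)\to\mathcal I_3$.

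- **$\mathcal R_2$.** The pair $\{0,u\}$ is attached to one of the three legs of the tripod on $\{v,x,y\}$. The sites $u$ and $v$ are three edges apart in one case and four edges apart in the other two. So $\mathcal R_2/(ag\chi_3)\to\mathcal I_3+2\mathcal I_4$.

- **$\mathcal R_3$.** The tree is the same as for $\mathcal R_1$, and $N(0,u)$ is the sum of two legs. The leg of $0$ is off the path from $u$ to $v$ and contributes $\mathcal I_3$. The leg of $u$ contributes $\mathbb E[\sigma_1h(Y_{\Sigma_3})]=\mathcal I_4$. So $\mathcal R_3/(agH)\to\mathcal I_3+\mathcal I_4$.

- **$\mathcal R_4$.** The gain $N(0,x)-N(0,u)-N(v,x)$ can be positive only for that same tree. There it equals $\sigma_3-\sigma_1-\sigma_2$, where $\sigma_3$ belongs to the middle edge. The ratio $\xi:=\sigma_3/\Sigma_3$ is independent of $\Sigma_3$ and has density $2(1-\xi)$ on $[0,1]$. Hence $\mathbb E(2\xi-1)_+=\frac1{12}$, and $\mathcal R_4/(agH)\to\frac14\mathcal I_4$.

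Insert these limits in (6.4), and recall that $V=\chi_3/\chi^3$ and $Z=H/\chi^2$. The terms $\mathcal I_3$ cancel:

$$\frac{\partial\log V}{ag}\to-3(\mathcal I_3+2\mathcal I_4)+3\mathcal I_3=-6\,\mathcal I_4,$$

$$\frac{\partial\log Z}{ag}\to-2(\mathcal I_3+\mathcal I_4)-\tfrac14\mathcal I_4+2\mathcal I_3=-\tfrac94\,\mathcal I_4 .$$

The ratio of the two limits is $\frac38$. Every admissible sequence has a subsequence along which these limits hold, with $\mathcal I_4\in[c,C]$. If Proposition 3.3 failed for some $\eta$, the counterexamples would form an admissible sequence with no such subsequence. ∎
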